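# Network Unreliability in Near-Linear Time, to Inverse-Polynomial Accuracy

Claude

*Autonomous unpublished manuscript*

**Abstract.** The unreliability of a graph is the probability that independent edge failures disconnect it. We give a $(1\pm\varepsilon)$-approximation in time $\tilde O(m+n+\min\{n\varepsilon^{-2},\varepsilon^{-11}\})$, for arbitrary edge failure probabilities. The previous best bound was $m^{1+o(1)}\varepsilon^{-O(1)}$, for a common failure probability. Our algorithm has only polylogarithmic overhead, and it remains near-linear when $\varepsilon$ is as small as $m^{-1/11}$.

## 1. Introduction

Let $G=(V,E)$ be an undirected graph with $n$ vertices and $m$ edges. Each edge $e$ fails independently with probability $p_e$. The *unreliability* $u$ is the probability that the surviving graph is disconnected. Computing $u$ is #P-hard [V], and Karger [K99] gave the first FPRAS. For a common failure probability, the best known running times for a $(1\pm\varepsilon)$-approximation are as follows.

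| Source | Running time |
|---|---|
| Karger [K20] | $\tilde O(n^2\varepsilon^{-2})$ |
| Cen, He, Li, Panigrahi [CHLP] | $m^{1+o(1)}\varepsilon^{-2}+\tilde O(n^{3/2}\varepsilon^{-3})$ |
| Cen, Li, Panigrahi [CLP] | $m^{1+o(1)}\varepsilon^{-O(1)}$ |

Zheng's recent FPRAS for hypergraphs [Z] does not improve these bounds for graphs. The $m^{o(1)}$ overhead in [CLP] comes from maximum-flow computations and from the variance of the estimator. The authors ask whether it can be made polylogarithmic. We show that it can, and we also separate the cost of accuracy from the size of the graph.

**Theorem 1.** For arbitrary $p_e\in[0,1]$ and $\varepsilon\in(0,1)$, a $(1\pm\varepsilon)$-approximation of $u$ can be computed, with probability at least $1-1/n$, in time
$$\tilde O\big(m+n+\min\{n\varepsilon^{-2},\ \varepsilon^{-11}\}\big).$$

Here $\tilde O$ hides powers of $\log n$ only. We count real arithmetic, $\exp$, $\ln$ and uniform random draws at unit cost. The hidden constants and powers are large and have not been optimized.

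Two intermediate results are also new.

**Theorem 2.** There is an $\tilde O(m+n)$-time preprocessing step that succeeds with probability at least $0.9$. After any successful run, one can generate independent copies of a variable $X$ with $\mathbb EX=u$ and $\mathbb EX^2=O(u^2)$, each in expected time $\tilde O(n)$.

**Theorem 3.** Let $F$ be the number of cuts all of whose edges fail. If $n$ is sufficiently large and $u\le n^{-1/3}$, then $\mathbb E[F(F-1)]=O(u^{3/2})$.

The exponent $3/2$ is tight for cycles. Building on Karger's phase transition [K20], [CLP] proved the bound $n^{-\Omega(1)}\mathbb EF$ when $\mathbb EF\le1/n$.

**Outline.** Section 3 shows that random contraction for time $t$ leaves $1+\tilde O(n(u/n)^{t/2})$ vertices in expectation, and proves Theorem 3. When $u\gtrsim1/n$, this shrinkage pays for the branching of recursive contraction [KS, K17], as shown in Section 4. For smaller $u$, Section 5 samples cuts from spanning trees. The division at $u\approx1/n$ follows [CLP], and tree-based importance sampling comes from [CHLP, CLP]. Section 6 proves Theorem 2. Section 7 finds the influential edges and randomly contracts only the others. This halves the number of vertices while changing $u$ by a factor $1\pm n^{-1/9}$, and yields Theorem 1.

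## 2. Preliminaries

In $O(m+n)$ time, contract edges with $p_e=0$, delete loops and edges with $p_e=1$, and merge parallel edges by multiplying their failure probabilities. If the result is a single vertex or is disconnected, then $u$ is $0$ or $1$. Otherwise we call it a *network*, with weights $w_e=\ln(1/p_e)$. From now on $n$ is only an upper bound on $|V|$, and we assume that it exceeds a sufficiently large absolute constant. Note that $m\le n^2$.

A *cut* is the set $\partial S$ of edges leaving a set $\emptyset\ne S\subsetneq V$. Let $\lambda$ be the minimum cut weight. We write $w(A,B)$ for the weight between disjoint vertex sets, and $w(\mathcal P)=\frac12\sum_{S\in\mathcal P}w(\partial S)$ for the weight crossing a partition $\mathcal P$.

The value $\lambda$ can be computed in $\tilde O(m+n)$ time with probability $1-1/n$ [K00]. For each integer $i\ge1$, at most $n^{2i}$ cuts have weight at most $i\lambda$ [KS].

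We use the standard continuous-time model. Copies of each edge $e$ arrive in an independent Poisson process of rate $w_e$, and $G_t$ is the multigraph of copies that have arrived by time $t$. Thus $G_1$ represents the surviving graph. Let $N_t$ be the number of components of $G_t$, and let $W_t$ be the weight crossing its component partition. Put
$$u(t)=\Pr[N_t\ge2],\qquad \mu(t)=\mathbb E[N_t-1].$$
The count $N_t$ drops by one at rate $W_t$, and $W_t$ is nonincreasing. Hence
$$\mu'(t)=-\mathbb EW_t,\qquad \mathbb EW_t\le\mu(t-h)/h\quad(0<h\le t).\tag{1}$$

The number of failed cuts is $F=2^{N_1-1}-1$. Define
$$z=\mathbb EF=\sum_Ce^{-w(C)},\qquad z_2=\mathbb E[F(F-1)]=\sum_{C\ne C'}e^{-w(C\cup C')}.$$
Then $e^{-\lambda}\le u\le z\le u+z_2$. By cut counting,
$$\lambda\ge20\ln n\quad\Longrightarrow\quad z\le\sum_{i\ge1}n^{2i+2-20i}\le2n^{-16}.\tag{2}$$

For a family $\mathcal A$ of cuts, let $Z_t(\mathcal A)=\sum_{C\in\mathcal A}\Pr[C\text{ fails}\mid G_t]$, where $0\le t\le1$. Expanding the square gives
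$$\mathbb E\,Z_t(\mathcal A)^2=\sum_{C,C'\in\mathcal A}\big(e^{-w(C)-w(C')}\big)^{1-t}\big(e^{-w(C\cup C')}\big)^{t}.\tag{3}$$

A network is *light* if $w(E)\le n\ln^3n$. In a light network, once prefix sums of the weights are stored, $G_1$ can be generated arrival by arrival in expected time $\tilde O(n)$.

## 3. The contraction process

### 3.1 Shrinkage

The first lemma follows from the classical comparison inequality for random-cluster measures (see [Gr]). We include the argument.

**Lemma 4.** For $q>1$ and $t>0$, we have $\mathbb E\,q^{N_{qt}-1}\le1/(1-u(t))$. In particular, $\mu(q)\ln q\le\ln\frac1{1-u}$.

*Proof.* Let $\mathbb Q$ be the law of the set of edges present in $G_{qt}$, reweighted by $q^{N_{qt}-1}$. Given the states of all other edges, the odds under $\mathbb Q$ that $e$ is present are at least
$$(e^{qtw_e}-1)/q\ge e^{tw_e}-1.$$
Revealing edges one at a time, we can therefore couple a sample of $\mathbb Q$ to contain the edges present in $G_t$. So
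$$1-u(t)\le\mathbb Q(\text{connected})\le1/\mathbb E\,q^{N_{qt}-1}.$$
The second claim is Jensen's inequality at $t=1$. ∎

The next lemma bounds the number of components at an earlier time by the number at a later time.

**Lemma 5.** If $0\le t<\tau$ and $a\ge2\mu(\tau)$, then $\mu(t)\le a\,(n/a)^{\sqrt{1-t/\tau}}$.

*Proof.* For $S\ne V$, let $\pi_S$ be the probability that $S$ is a component of $G_t$, and let $\nu(t)=\sum_S\pi_S$. Then $\mu\le\nu\le2\mu$, and $\sum_S\pi_Sw(\partial S)=-2\mu'(t)$ by (1).

A component $S$ of $G_t$ is still a component at time $\tau$ with probability $e^{-(\tau-t)w(\partial S)}$. By Jensen's inequality and $\nu\ge\mu$,
$$a\ge\nu(\tau)\ge\nu(t)\,e^{2(\tau-t)\mu'(t)/\nu(t)}\ge\mu(t)\,e^{2(\tau-t)\mu'(t)/\mu(t)}.$$
With $y(t)=\ln(\mu(t)/a)$, this says $y+2(\tau-t)y'\le0$. Hence $y(t)/\sqrt{\tau-t}$ is nonincreasing. Finally, $y(0)\le\ln(n/a)$. ∎

**Corollary 6.** Suppose $n^{-20}\le v\le1$ and $u\le\min\{v,1-1/n\}$. Then
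$$\mu(t)=O\big(n\log n\cdot(v/n)^{t/2}\big)\quad(0\le t\le1),\qquad \mathbb EW_1\le v\,n^{o(1)}.$$

*Proof.* Put $h=1/\ln n$, $\tau=1+h$ and $a=8v\ln^2n\le n$. Since $\ln\frac1{1-u}\le2u\ln n$ and $\ln\tau\ge h/2$, Lemma 4 gives $a\ge2\mu(\tau)$.

We have $1-\sqrt{1-t/\tau}\ge t/2-h/2$. So Lemma 5 gives $\mu(t)\le n(a/n)^{t/2}(n/a)^{h/2}$, and the last factor is $O(1)$. Also, by (1) and Lemma 5,
$$\mathbb EW_1\le\mu(1-h)/h\le a(n/a)^{\sqrt{2h}}/h=v\,n^{o(1)}.\qquad∎$$

### 3.2 Proof of Theorem 3

Note that $\lambda\ge\ln(1/u)\ge\frac13\ln n$ is large. Step 2 below is in the spirit of the conditional bounds of [HS, K20]. The use of Cauchy–Schwarz in Step 4 was suggested by Gladkov's three-point inequality [Gl].

**Step 1: an exponential moment.** Lemma 4 gives $\mu(1.01)\le200u$. Apply Lemma 5 with $\tau=1.01$, $t=0.97$ and $a=400n^{-1/3}$. Since $\sqrt{1-t/\tau}<1/5$,
$$u(0.97)\le\mu(0.97)\le a^{4/5}n^{1/5}\le400n^{-1/15}\le1/2.$$
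As $1.01\cdot0.97<0.98$, Lemma 4 now gives $\mathbb E\,1.01^{N_{0.98}}\le3$.

**Step 2: deleting edges.** For $D\subseteq E$, let $N^D_t$ count the components of $G_t$ after all copies of edges in $D$ are deleted. With $\Delta=w(D)/\lambda$, we claim
$$\mathbb E\,3^{N^D_{0.99}}\le12e^{4\Delta}.\tag{4}$$

Let $b=1+\lfloor2\Delta\rfloor$ and $R_t=\max\{N_t^D-b,0\}$. While $R_t$ is positive, it drops by one at rate at least $N^D_t\lambda/2-w(D)\ge R_t\lambda/2$. Using $R\binom{R-1}{k-1}=k\binom Rk$, we get
$$\frac d{dt}\mathbb E\binom{R_t}k\le-\frac{k\lambda}2\,\mathbb E\binom{R_t}k.$$

Next, $R_{0.98}\le N_{0.98}+P$, where the number $P$ of deleted copies is Poisson with mean at most $w(D)$. Cauchy–Schwarz and Step 1 give
$$\mathbb E(1+1/\lambda)^{R_{0.98}}\le(3e^{3\Delta})^{1/2}.$$
Thus $\mathbb E\binom{R_{0.98}}k\le2e^{1.5\Delta}\lambda^k$, and
$$\mathbb E\,3^{R_{0.99}}=\sum_{k\ge0}2^k\,\mathbb E\binom{R_{0.99}}k\le2e^{1.5\Delta}\sum_{k\ge0}\big(2\lambda e^{-\lambda/200}\big)^k\le4e^{1.5\Delta}.$$
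Multiplying by $3^b\le3\cdot9^\Delta$ proves (4).

For a colouring $\chi$ of $U\subseteq V$, let $w(\chi)$ be the weight of the bichromatic edges inside $U$. Then $e^{-w(\chi)}$ is the probability that $\chi$ is constant on each component of $G_1[U]$. There are at most $N_1^{\partial U}$ such components, so (4) gives
$$\sum_{\chi:U\to\{1,2,3\}}e^{-w(\chi)}\le12e^{4w(\partial U)/\lambda}.\tag{5}$$

**Step 3: perturbing time.** Let $z(s)=\sum_Ce^{-sw(C)}=\mathbb E\,2^{N_s-1}-1$. By (4) with $D=\emptyset$, we have $z(0.99)\le12$. Hence $z\le12e^{-\lambda/100}=o(1)$. Hölder's inequality and $z\ge e^{-\lambda}$ give
$$z^*:=z(1-8/\lambda)\le z^{1-800/\lambda}\,12^{800/\lambda}=O(z).$$

**Step 4: uncrossing.** For $\emptyset\ne S\subsetneq V$, let $y_S=\sum e^{-w(B,S\setminus B)}$, summed over unordered partitions $\{B,S\setminus B\}$ of $S$ into two nonempty sets.

If $C'\ne C$, then $C'$ splits a side $S$ of $C$. The cut $C'$ is determined by that split and a two-colouring of $V\setminus S$. By (5) and Cauchy–Schwarz,
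$$z_2\le12\sum_Se^{-(1-4/\lambda)w(\partial S)}y_S\le12\,(2z^*)^{1/2}\Big(\sum_Se^{-w(\partial S)}y_S^2\Big)^{1/2}.$$

A term of the last sum, expanded, consists of $S$ and two splits of $S$. Their $2\times2$ table of intersections has no empty row or column. So we can choose sides $B,B'$ of the two splits such that $S_1=B\cap B'$ and $S_2=S\setminus(B\cup B')$ are both nonempty.

Let $\chi$ colour $U=V\setminus(S_1\cup S_2)$ by the classes $B\setminus B'$, $B'\setminus B$ and $V\setminus S$. The triple $(S_1,S_2,\chi)$ determines the term. Checking each type of edge shows that
$$w(\partial S)+w(B,S\setminus B)+w(B',S\setminus B')\ \ge\ w(\partial S_1)+w(\partial S_2)+w(\chi).$$
Indeed, the difference is $w(B\setminus B',B'\setminus B)$. Sum over $\chi$ using (5) and $w(\partial U)\le w(\partial S_1)+w(\partial S_2)$. This gives
$$\sum_Se^{-w(\partial S)}y_S^2\le12\Big(\sum_{S_1}e^{-(1-4/\lambda)w(\partial S_1)}\Big)^2\le12(2z^*)^2.$$
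Therefore $z_2=O(z^{3/2})$. Since $z=o(1)$ and $z\le u+z_2$, we get $z=O(u)$ and $z_2=O(u^{3/2})$. ∎

In particular,
$$u\le n^{-1/3}\quad\Longrightarrow\quad z-u=O(u^{3/2})\ \text{ and }\ z+z_2\le2u.\tag{6}$$

### 3.3 Correlated samples

An event is *decreasing* if it depends only on which edges are present and is preserved by deleting edges. Hypercontractivity for decreasing functions of a Poisson process is due to Nourdin, Peccati and Yang [NPY]. We prove the form we need.

**Lemma 7.** For a decreasing event $A$ of $G_1$ and $t\in[0,1]$,
$$\mathbb E\big[\Pr(A\mid G_t)^2\big]\le\Pr(A)^{2/(1+t)}\le\Pr(A)^{2-2t}.$$

*Proof.* The left side is the probability that $A$ holds in two conditionally independent continuations of $G_t$. Put $r=1+t$.

Consider one edge of small weight $\eta$, with presence indicators $\alpha,\alpha'$ in the two continuations. For $f=1-a\alpha$ and $g=1-b\alpha'$, uniformly in $a,b\in[0,1]$,
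$$\mathbb E\,fg=1-\eta(a+b-tab)+O(\eta^2),\qquad\|f\|_r=1-\eta\int_0^a(1-s)^t\,ds+O(\eta^2).$$
The integral is at most $a-ta^2/2$, and $ab\le(a^2+b^2)/2$. So $\mathbb E\,fg\le(1+O(\eta^2))\|f\|_r\|g\|_r$. By scaling, this holds for all nonnegative nonincreasing $f,g$ of one edge.

Taking the $L^r$ norm in one coordinate preserves nonnegativity and monotonicity in the others. The inequality therefore extends by induction to many edges, with one error factor per edge.

Now split each edge into $k$ parallel edges of weight $w_e/k$, which changes neither side of the lemma. The total error factor is $(1+O(k^{-2}))^{mk}$, which tends to $1$ as $k\to\infty$. Take $f=g=\mathbf 1_A$. ∎

Let $\Phi(t)=\mathbb E[\Pr(N_1\ge2\mid G_t)^2]$.

**Lemma 8.** If $u\le v$ and $1/(2n)\le v\le1$, then $\Phi(t)\le4v^2(n/v)^{t/2}$ for all $t\in[0,1]$.

*Proof.* If $v\ge n^{-1/3}$, Lemma 7 gives $\Phi(t)\le v^{2-2t}$, and $v^{-4}\le n/v$.

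Otherwise, apply Hölder's inequality to (3) for the family of all cuts, and use (6):
$$\Phi(t)\le z^{2(1-t)}(z+z_2)^t\le(2v)^{2-t}.$$
Finally, $(2v)^{-2}\le n/v$. ∎

## 4. Recursive contraction

**Proposition 9.** Given a light network and $v\in[1/(2n),1]$ with $u\le v$, one can generate $X_v$ with $\mathbb EX_v=u$ and $\mathbb EX_v^2=O(v^2\log n)$ in expected time $\tilde O(n)$.

*Proof.* If $v>1/2$, return the indicator that a sample of $G_1$ is disconnected.

Otherwise let $L=\lceil\frac12\log_2(n/v)\rceil$. Generate independent *pools* $\Pi_1,\dots,\Pi_L$, each distributed as $G_1$. Take a complete binary tree of depth $L$. Each node at depth $i\ge1$ selects each edge copy in $\Pi_i$ independently with probability $1/L$. The graph of a node is the union of the selections on its root path. Let $X_v$ be the fraction of leaves whose graph is disconnected.

*Mean.* By Poisson thinning, a graph at depth $i$ is distributed as $G_{i/L}$. Thus $\mathbb EX_v=u$.

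*Second moment.* Consider two leaves whose lowest common ancestor has depth $j$. The copies they share and the copies private to each form three independent Poisson multigraphs. The shared one is distributed as $G_{t_j}$, where
$$t_j=\frac jL+\frac{L-j}{L^2}\le\min\Big\{1,\frac{j+1}L\Big\},$$
and each private one as $G_{1-t_j}$. By Lemma 8, both leaves are disconnected with probability
$$\Phi(t_j)\le4v^22^{Lt_j}\le8v^22^j.$$
At most a $2^{-j}$ fraction of ordered pairs of leaves meet at depth $j$. Hence $\mathbb EX_v^2\le8(L+1)v^2$.

*Time.* A node at depth $i$ stores one vertex per component of its graph, and those copies from $\Pi_{i+1},\dots,\Pi_L$ that join different components. Its children are computed in time linear in this size.

The root has expected size at most $n+Lw(E)=\tilde O(n)$. For $i\ge1$, the later pools are independent of the node's graph. By (1) and Corollary 6, its expected size is at most
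$$1+\mu(i/L)+L\,\mathbb EW_{i/L}\le1+(1+L^2)\,\mu\big((i-1)/L\big)=1+\tilde O(n2^{-i}).$$
There are $2^i$ nodes at depth $i$, and $2^L=O(n)$. The total is $\tilde O(n)$. ∎

## 5. Sampling cuts

A *ranked tree* $T$ is a spanning tree of $G$ with its edges numbered $e_1,\dots,e_{|V|-1}$. Put $J_T(C)=\{j:e_j\in C\}$. The map $C\mapsto J_T(C)$ is a bijection from cuts to nonempty index sets. We represent cuts by pairs $(T,J)$.

Cuts are evaluated by range searching, as in [CHLP]. In a preorder numbering of $T$, each side of the cut $(T,J)$ is a union of $O(|J|)$ intervals. Store the edges of $G$ as points in a two-dimensional range tree. After $\tilde O(m+n)$ preprocessing, any fixed edge function can then be summed over the cut in time $\tilde O(|J|^2)$. We use only $\tilde O(1)$ trees and edge functions.

A *sampler of quality $\Lambda$* for a family $\mathcal A$ of cuts runs in expected time $\tilde O(1)$. It returns $Y\in[0,\Lambda z]$ and, if $Y>0$, a cut $C\in\mathcal A$, such that
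$$\mathbb E[Y\mathbf 1_{C=C_0}]=e^{-w(C_0)}\quad\text{for every }C_0\in\mathcal A.$$
Here $\Lambda$ is an integer known to the algorithm. Call a cut *near* if its weight is at most $1.48\lambda$, and *far* otherwise.

**Proposition 10.** In $\tilde O(m+n)$ time, with probability $1-O(1/n)$, one can build:

- (a) a sampler of quality $\tilde O(n)$ for all cuts, if $G$ is light and $n^{-21}\le z\le1/n$;
- (b) a sampler of quality $\tilde O(1)$ for the near cuts, in any network;
- (c) a sampler of quality $\tilde O(1)$ for all cuts, if $\lambda\ge20\ln n$.

### 5.1 Packing ranked trees

We combine edge sampling with multiplicative weights, as in [PST, K00], but let the length of a tree edge depend on its rank. Fix $\delta=1/(21\ln n)$.

**Lemma 11.** Let $0<\ell_1\le\dots\le\ell_{|V|-1}\le2\ell_1$, with $w(E)/\ell_1=\tilde O(m+n)$. In $\tilde O(m+n)$ time one can compute $\tilde O(1)$ ranked trees with the following guarantee. Suppose that
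$$w(\mathcal P)\ge\ell_1+\dots+\ell_{|\mathcal P|-1}\quad\text{for every partition }\mathcal P.\tag{7}$$
Then, with probability $1-O(n^{-2})$, every cut $C$ has a tree $T$ in the list with $\sum_{j\in J_T(C)}\ell_j\le(1+\delta)w(C)$.

*Proof.* Put $\eta=\delta/8$ and $\kappa=18\ln n/(\eta^2\ell_1)$. Replace each edge $e$ by $\lceil\kappa w_e\rceil$ copies, and keep each with probability $\kappa w_e/\lceil\kappa w_e\rceil$. The resulting multigraph $H$ has $M=\tilde O(m+n)$ edges. If it is disconnected, return any ranked tree of $G$.

Otherwise start with $y_e=1$ on $H$ and run $I=\lceil2\ell_1\kappa\eta^{-2}\ln(2M)\rceil=\tilde O(1)$ rounds. In each round:

1. Add to the list a minimum spanning tree of $H$ under $y$, ranked so that $y_{e_1}\ge y_{e_2}\ge\cdots$.
2. Multiply each $y_{e_j}$ by $(1+\eta)^{\ell_j/(2\ell_1)}$.

Assume (7), so that $\lambda\ge\ell_1$. Consider a cut $C$ with weight in $[i\lambda,(i+1)\lambda)$. By Chernoff's bound, it has $(1\pm\eta)\kappa w(C)$ edges in $H$, except with probability $2n^{-6i}$. By cut counting, this holds for all cuts with probability $1-O(n^{-2})$. Assume it does.

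Fix a round and a threshold $s\ge0$. The tree edges with $y>s$ form a prefix $e_1,\dots,e_{k-1}$, and deleting them leaves $k$ parts. By minimality of the tree, every edge of $H$ between these parts has $y>s$. So (7) gives
$$(1-\eta)\kappa\sum_{j:\,y_{e_j}>s}\ell_j\le|\{e\in H:y_e>s\}|.$$
Integrating over $s$ gives $(1-\eta)\kappa\sum_j\ell_jy_{e_j}\le\sum_ey_e$. Since $(1+\eta)^b\le1+\eta b$ for $b\in[0,1]$, each round multiplies $\sum_ey_e$ by at most $\exp\big(\eta/(2\ell_1(1-\eta)\kappa)\big)$.

Let $\sigma_e$ be the total length assigned to $e\in H$ over all rounds. Its final value $y_e=(1+\eta)^{\sigma_e/(2\ell_1)}$ is at most the final sum. Using $\ln(1+\eta)\ge\eta/(1+\eta)$, we get
$$\frac{\sigma_e}I\le(1+\eta)\Big(\frac{2\ell_1\ln M}{\eta I}+\frac1{(1-\eta)\kappa}\Big)\le\frac{(1+\eta)^2}{(1-\eta)\kappa}.$$
Sum this over the edges of $H$ in $C$. The average of $\sum_{j\in J_T(C)}\ell_j$ over the list is at most $\frac{(1+\eta)^3}{1-\eta}w(C)\le(1+\delta)w(C)$. ∎

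Apply the lemma to the capped weights $\min\{w_e,\lambda\}$, whose minimum cut is still $\lambda$, with all $\ell_j=\lambda/2$. We obtain a list $\mathcal T_0$ in which every cut $C$ has a tree $T$ with
$$|J_T(C)|\le2(1+\delta)\,w(C)/\lambda.\tag{8}$$

### 5.2 Proof of Proposition 10(a)

Put $x_j=3/\sqrt{nj}$ and $x_T(C)=\prod_{j\in J_T(C)}x_j$. Then $x_j\ge1/n$ and $\sum_jx_j\le6$.

Given a list $\mathcal T$ of $\tilde O(1)$ ranked trees, the *product sampler* picks $T\in\mathcal T$ uniformly. It puts each index $j$ into $J$ independently with probability $x_j/(1+x_j)$. It thus produces a cut $C$ with probability
$$q(C)=\frac{\sum_{T\in\mathcal T}x_T(C)}{|\mathcal T|\prod_j(1+x_j)}\ge\frac{\max_Tx_T(C)}{e^6|\mathcal T|}.\tag{9}$$
It returns $Y=e^{-w(C)}/q(C)$, or $Y=0$ if $J$ is empty.

Successive elements of $J$ are generated by binary search in prefix products. Range queries give $w(C)$ and every $\ln x_T(C)$. Since $\mathbb E|J|^2=O(1)$, the expected time is $\tilde O(1)$. By (9), it suffices to find a list in which every cut has a tree with
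$$e^{-w(C)}\le3nz\,x_T(C).\tag{10}$$

For each $\beta=\ln n+i$ with integer $0\le i\le20\ln n$, run Lemma 11 with $\ell_j=(\beta+\ln j)/2$. Note that $\ell_j\le\beta=2\ell_1\le1/\delta$. Let $\mathcal T$ be the union of the lists. One choice of $\beta$ satisfies $z\le e^{-\beta}\le\min\{3z,1/n\}$. Fix it.

We check (7) by the degree-cut argument of [CLP]. A partition into two parts has weight at least $\ln(1/z)\ge\beta$. A partition $\mathcal P$ into $k\ge3$ parts gives $k$ distinct cuts, so convexity yields
$$e^{-\beta}\ge z\ge ke^{-2w(\mathcal P)/k}.$$
Thus $w(\mathcal P)\ge k(\beta+\ln k)/2$, and (7) holds.

Since $\ell_j/(1+\delta)\ge\ell_j-1$, every cut $C$ has a tree $T$ such that, with $J=J_T(C)$,
$$e^{-w(C)}\le\prod_{j\in J}e^{1-\ell_j}\le(ne^{-\beta})^{|J|/2}\,x_T(C).$$
If $|J|\ge2$, this implies (10), because $ne^{-\beta}\le\min\{1,3nz\}$. If $|J|=1$, then (10) follows from $e^{-w(C)}\le z$ and $x_j\ge1/n$. ∎

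### 5.3 Proof of Proposition 10(b) and (c)

Call a positive matrix $M$ *TP2* if $M_{ij}M_{i'j'}\ge M_{ij'}M_{i'j}$ whenever $i\le i'$ and $j\le j'$. The *mass* of a matrix is the sum of its entries.

**Lemma 12.** Let $M$ be an $a\times b$ TP2 matrix, with $a,b\le n$, whose entries can be evaluated in $\tilde O(1)$ time. In $\tilde O(a+b)$ time one can build a matrix $\hat M\ge M$ whose mass is $O(\log n)$ times that of $M$. Its mass is known, and an entry can be drawn with probability proportional to $\hat M$, together with its value, in $\tilde O(1)$ time.

*Proof.* Evaluate the middle row $r$. Choose a weighted median $c$ of that row, so that the entries strictly on either side of $c$ carry at most half of its mass. Evaluate column $c$, and put
$$R_{ij}=M_{ic}M_{rj}/M_{rc}.$$
By the TP2 property, $R_{ij}\ge M_{ij}$ when $(i-r)(j-c)\le0$, and $R_{ij}\le M_{ij}$ when $(i-r)(j-c)\ge0$.

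Set $\hat M=R$ on the first region. Recurse on the remaining submatrices $\{i<r,\,j<c\}$ and $\{i>r,\,j>c\}$. By the choice of $c$,
$$\sum_{i<r,\,j>c}R_{ij}\le\sum_{i<r,\,j\le c}R_{ij}\le\sum_{i<r,\,j\le c}M_{ij},$$
and symmetrically for $i>r$, $j<c$. Also $R=M$ on row $r$ and column $c$. So each call assigns at most twice the mass of its submatrix.

Calls at the same depth use disjoint rows and columns, and the depth is $O(\log n)$. This gives the bounds on mass and time. Finally, $\hat M$ consists of disjoint rank-one rectangles. Prefix sums let us draw a rectangle, then a row and a column. ∎

*Proof of (b).* By (8), every near cut contains at most two edges of some tree in $\mathcal T_0$. Call the first such tree its *owner*. We arrange these cuts into TP2 matrices, using the path-pairing and Monge structure of [MN, GMW].

Fix $T\in\mathcal T_0$, and let $C_e$ be the cut whose only tree edge is $e$. The cut whose tree edges are $e$ and $f$ has weight $w(C_e)+w(C_f)-2w(C_e\cap C_f)$. If it is near, then
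$$2w(C_e\cap C_f)\ge w(C_e)-0.48\lambda\ge w(C_e)/2.$$
So an edge drawn from $C_e$ proportionally to weight has $f$ on its tree path with probability at least $1/4$.

Partition the edges of $T$ into heavy paths, so that every tree path meets $O(\log n)$ of them. For each tree edge $e$, use the range tree to draw $\lceil20\ln n\rceil$ edges from $C_e$. Let $L(e)$ be the set of $O(\log^2n)$ heavy paths met by their tree paths. With probability $1-O(1/n)$, for every tree and every near pair $\{e,f\}$, the heavy path of $f$ is in $L(e)$ and vice versa.

Form *blocks*, whose rows and columns are tree edges, as follows.

- For each unordered pair of distinct heavy paths $P,P'$, take rows $\{e\in P:P'\in L(e)\}$ and columns $\{f\in P':P\in L(f)\}$, if both sets are nonempty. Split each path at its vertex closest to the other. This gives at most four blocks.
- Split each heavy path into halves, take one half as rows and the other as columns, and recurse on both halves.

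The blocks have $\tilde O(n)$ rows and columns in total and are built in $\tilde O(n)$ time. Each pair of tree edges occurs at most once, and every near pair occurs.

In each block, all the edges lie on one tree path, with the rows before the columns. After ordering, the block's cuts are therefore $\partial(A_i\cup B_j)$, for chains $A_1\subset A_2\subset\cdots$ and $B_1\subset B_2\subset\cdots$ with all $A_i\cap B_j=\emptyset$. Their failure probabilities are
$$M_{ij}=\exp\big(-w(\partial A_i)-w(\partial B_j)+2w(A_i,B_j)\big).$$
This matrix is TP2, since
$$\frac{M_{ij}M_{i'j'}}{M_{ij'}M_{i'j}}=\exp\big(2w(A_{i'}\setminus A_i,\,B_{j'}\setminus B_j)\big)\ge1.$$

Add each cut $C_e$ as a $1\times1$ block. The blocks of one tree have total mass at most $z$. Apply Lemma 12 to all blocks of all trees, obtaining total mass $Q=\tilde O(1)\cdot z$.

Draw an entry with probability $\hat M_{ij}/Q$. If its cut is near and its tree is the owner, return $Y=QM_{ij}/\hat M_{ij}\le Q$. Otherwise return $Y=0$. Range queries check both conditions. Each near cut is accepted at exactly one entry, which proves (b). ∎

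*Proof of (c).* Let $C$ be far, and take $T\in\mathcal T_0$ satisfying (8). Then
$$w(C)-\lambda\ge0.3\,w(C)\ge0.1\,\lambda|J_T(C)|\ge|J_T(C)|\ln n.$$
Hence $e^{-w(C)}\le z\,x_T(C)$. By (9), the product sampler on $\mathcal T_0$, with $Y$ set to zero on near cuts, has quality $\tilde O(1)$ for the far cuts. Use it or the sampler of (b) with probability $1/2$ each, and double $Y$. ∎

## 6. Proof of Theorem 2

We pass from $z$ to $u$ by the coverage correction of [KLM]. Given a sampler of quality $\Lambda$ for all cuts, draw $\Lambda$ independent pairs $(C_i,Y_i)$, and let $Z$ be the average of the $Y_i$. Then
$$\mathbb EZ=z,\qquad\mathbb EZ^2\le2z^2,\qquad Z\le\Lambda z.$$
Choose $C=C_i$ with probability proportional to $Y_i$. Generate a fresh $G_1$, delete the edges of $C$, and let $F^*\ge1$ be the number of failed cuts, computed from the number of components. If $Z=0$, put $F^*=1$. Then
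$$\mathbb E[Z/F^*]=\sum_C\Pr[C\text{ fails}]\;\mathbb E[1/F\mid C\text{ fails}]=u.\tag{11}$$

Below, $\xi$ is an independent Bernoulli variable with mean $n^{-2}$. An $O(m+n)$-time computation performed only when $\xi=1$ has expected cost $O(1)$. The preprocessing begins by computing $\lambda$.

**Case 1: $\lambda\ge20\ln n$.** Use Proposition 10(c), and return
$$X=Z-n^2\xi Z(1-1/F^*),$$
computing $F^*$ only if $\xi=1$. By (11), $\mathbb EX=u$. By (2) and (6), $z-u=O(n^{-8}u)$. Therefore
$$\mathbb EX^2\le2z^2+n^2\Lambda z(z-u)=O(u^2).$$

**Case 2: $\lambda<20\ln n$.** Here $u>n^{-20}$.

*Making the network light.* Let $k=\lceil23\log_2n\rceil$. Sample the component partitions of $k$ independent copies of $G_{1/k}$. Contract each class of their common refinement, obtaining $G'$ with unreliability $u'\le u$. By (1), the expected total weight of $G'$ is at most $k^2n$.

Suppose two vertices are separated in $G_{1/k}$ with probability $s$. They are merged in $G'$ with probability $(1-s)^k$. They are separated in an independent $G_1$ with probability at most $s^k$. If $G_1$ is disconnected but its image in $G'$ is connected, then some merged pair is separated in $G_1$. Hence
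$$\mathbb E[u-u']\le n^24^{-k}\le n^{-44}.$$
By Markov's inequality, with probability $1-o(1)$, the network $G'$ is light and $u-u'\le n^{-42}$. In particular $u'\ge n^{-21}$.

*Finding the scale of $u'$.* Start with $v=1$. Average $O(\log^2n)$ copies of $X_v$ from Proposition 9 on $G'$, to estimate $u'$ within $\pm v/8$. If the estimate exceeds $3v/8$, stop. Otherwise halve $v$, and repeat unless $v<1/(2n)$.

Accurate estimates maintain $u'\le v$. By Chebyshev's inequality, with a suitable constant, all $O(\log n)$ estimates are accurate with probability at least $0.99$. A time limit of $\tilde O(n)$ adds at most $0.01$ to the failure probability, by Markov's inequality. There are two outcomes.

- If $v/4<u'\le v$, let $X'$ be the average of $\lceil\ln n\rceil$ copies of $X_v$.
- If $u'<1/(2n)$, then $n^{-21}\le z(G')\le2u'<1/n$ by (6). Use Proposition 10(a) on $G'$, and let $X'=Z/F^*$.

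In both cases $\mathbb EX'=u'$ and $\mathbb EX'^2=O(u'^2)$. The expected time is $\tilde O(n)$ because $G'$ is light.

*Removing the bias.* Let $B$ indicate that a fresh $G_1$ is disconnected while its image in $G'$ is connected. Return $X=X'+n^2\xi B$, computing $B$ only if $\xi=1$. The added term has mean $u-u'$ and second moment $n^2(u-u')\le n^{-40}\le u^2$. ∎

**Corollary 13.** A $(1\pm\varepsilon)$-approximation of $u$ can be computed in time $\tilde O(m+n\varepsilon^{-2})$ with probability $1-1/n$.

*Proof.* Preprocess and average $O(\varepsilon^{-2})$ copies of $X$, under a time limit. By the inequalities of Chebyshev and Markov, this succeeds with probability at least $0.8$. Take the median of $O(\log n)$ independent runs. ∎

## 7. Halving the network

Let $A_e$ be the event that the endpoints of $e$ lie in different components of $G_1$. Put $\theta=n^{-0.23}$, and call $e$ *influential* if $\Pr(A_e)\ge\theta u$.

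We show that partially revealing the other edges barely changes $u$. This is the principle behind noise sensitivity [BKS]; compare also the use of marginals to accelerate counting in [AD]. The main task is to find the influential edges in near-linear time.

**Lemma 14.** In $\tilde O(m+n)$ time one can compute an instance with at most $n/2$ vertices and at most $m$ edges whose unreliability is $(1\pm n^{-1/9})u$, with probability $1-O(\log^{-4}n)$.

*Proof.* We run under a time limit. We assume that the calls to the minimum cut algorithm, Proposition 10 and Corollary 13 succeed, which excludes probability $O(1/n)$.

Suppose first that $\lambda\ge20\ln n$. Average $Y$ over $n$ draws from Proposition 10(c). The result is $(1\pm n^{-1/4})z$, except with probability $\tilde O(n^{-1/2})$. Also $z=(1+O(n^{-8}))u$. Output a single edge with this estimate, capped at $1$, as its failure probability.

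Now suppose $\lambda<20\ln n$, so that $u>n^{-20}$. Use Corollary 13 to find $v\le1$ with $u\le v\le2u$. Set
$$t=\Big\lfloor\frac{\ln n}{400\ln\ln n}\Big\rfloor^{-1},\qquad\rho=(v/n)^{t/2},\qquad r=\Big\lceil\frac1{\rho\ln^6n}\Big\rceil.$$
Then $n^{0.02t}\ge\ln^8n$, $\rho\le\ln^{-200}n$, and $r=\tilde O(1)$.

**The algorithm.** Form a set $D$ of *protected* edges in two ways.

1. Sample $G_t$ independently $r$ times. Protect every edge whose endpoints are separated in some sample.
2. Draw $\lceil n^{1/4}\rceil$ times from the near-cut sampler. Protect every edge of every returned cut.

To perform step 2 in $\tilde O(m+n)$ time, give each returned cut a random $O(\log n)$-bit string and XOR it onto that cut's one or two tree edges. Label each vertex by the XOR along its root paths in all the trees. With probability $1-1/n$, two vertices have different labels exactly when some returned cut separates them.

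Next, take a fresh $G_t$, and let $G^\circ$ consist of its unprotected edges. Contract the components of $G^\circ$ in $G$, and multiply the weights of the unprotected edges by $1-t$. The resulting instance $G'$ has unreliability
$$u'=\Pr[N_1\ge2\mid G^\circ].$$
Thus $\mathbb Eu'=u$ for every fixed $D$. Output $G'$ if it has at most $n/2$ vertices. Otherwise output two isolated vertices.

If $u>1-1/n$, then $\operatorname{Var}u'\le u(1-u)\le1/n$, and either output is accurate enough with the required probability. So assume $u\le1-1/n$, which allows us to use Corollary 6.

**Size.** By (1) with $h=1/\ln n$ and Corollary 6, we have $\mathbb EW_t=O(n\rho\log^2n)$. Therefore
$$\mathbb E\,w(D)\le r\,\mathbb EW_t+O(n^{1/4}\log n)=O(n/\log^4n).$$
Deleting one edge copy creates at most one component. So the expected number of vertices of $G'$ is at most
$$1+\mu(t)+t\,\mathbb E\,w(D)=O(n/\log^4n).$$
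It exceeds $n/2$ with probability $O(\log^{-4}n)$.

**Influential edges are protected.** Fix an influential edge $e$, and let $s_e$ be the probability that its endpoints are separated in $G_t$. If
$$s_e=\Omega\big(n^{0.02t}(u/n)^{t/2}\big),\tag{12}$$
then $rs_e=\Omega(\log^2n)$, so step 1 misses $e$ with probability $n^{-\omega(1)}$.

Suppose $u\ge n^{-1/2}$. The graph $G_1$ is a union of $1/t$ independent copies of $G_t$, so $\Pr(A_e)\le s_e^{1/t}$. Thus
$$s_e\ge(\theta u)^t=(\theta^2un)^{t/2}(u/n)^{t/2}.$$
Since $\theta^2un\ge n^{0.04}$, this gives (12).

Suppose instead that $u<n^{-1/2}$. By the union bound, $\sum_{C\ni e}e^{-w(C)}\ge\theta u$. If near cuts contribute at least half of this sum, then each draw in step 2 contains $e$ with probability at least $\theta u/(2\Lambda z)\ge\theta/(4\Lambda)$, where $\Lambda=\tilde O(1)$. Step 2 then misses $e$ with probability $n^{-\omega(1)}$.

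In the remaining case, the family $\mathcal A$ of far cuts containing $e$ satisfies
$$\zeta:=\sum_{C\in\mathcal A}e^{-w(C)}\ge\theta u/2.$$
The diagonal terms of (3) sum to at most
$$\zeta e^{-1.48(1-t)\lambda}\le\zeta u^{1.47}\le\zeta\,\theta u\le2\zeta^2.$$
By Hölder's inequality, the other terms sum to at most $\zeta^{2-2t}z_2^t$. Theorem 3 gives $z_2/\zeta^2=O(\theta^{-2}u^{-1/2})$.

The variable $Z_t(\mathcal A)$ has mean $\zeta$, and it is positive only if the endpoints of $e$ are separated in $G_t$. The second moment method gives
$$s_e\ge\frac1{2+(z_2/\zeta^2)^t}=\Omega\big((\theta^2u^{1/2})^t\big)=\Omega\big(n^{0.04t}(u/n)^{t/2}\big).$$
So (12) holds here too. By a union bound, $D$ contains all influential edges with probability $1-O(1/n)$.

**Accuracy.** Fix such a set $D$. For $e\notin D$, let $\Delta_e$ be the decrease in $u'$ caused by adding a copy of $e$ to $G^\circ$. Then $0\le\Delta_e\le\Pr(A_e\mid G^\circ)$. Jensen's inequality and Lemma 7 give
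$$\mathbb E\Delta_e^2\le\mathbb E\big[\Pr(A_e\mid G_t)^2\big]\le\Pr(A_e)^{2-2t}\le(\theta u)^{1-2t}\Pr(A_e).$$
Apply the Efron–Stein inequality to the presence indicators of the edges of $G^\circ$. Since $\Delta_e=0$ when $e$ is already present, it reads
$$\operatorname{Var}u'\le\sum_{e\notin D}(1-e^{-tw_e})\,\mathbb E\Delta_e^2\le(\theta u)^{1-2t}\sum_ew_e\Pr(A_e).$$
The last sum is $\mathbb EW_1$, which is at most $u\,n^{o(1)}$ by Corollary 6. Also $(\theta u)^{-2t}=\tilde O(1)$. Hence $\operatorname{Var}u'\le n^{-0.23+o(1)}u^2$. Since $2/9<0.23$, Chebyshev's inequality gives $|u'-u|\le n^{-1/9}u$, except with probability $n^{-\Omega(1)}$. ∎

**Proof of Theorem 1.** Let $K$ be a sufficiently large constant, and put $n_i=\lfloor n/2^i\rfloor$. Apply Lemma 14 with vertex bounds $n_0,n_1,\dots$ for as long as $n_i>K\varepsilon^{-9}$. Simplify each new instance as in Section 2, and stop if it becomes trivial. This takes $\tilde O(m+n)$ time in total.

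The failure probabilities sum to $\sum_iO(\log^{-4}n_i)\le0.1$. The relative errors sum to $\sum_in_i^{-1/9}=O(K^{-1/9}\varepsilon)$. So with probability at least $0.9$, the final instance has unreliability $(1\pm\varepsilon/3)u$. It has at most $\min\{n,K\varepsilon^{-9}\}$ vertices.

Apply Corollary 13 to this instance with accuracy $\varepsilon/3$. This takes time $\tilde O(m+\min\{n\varepsilon^{-2},\varepsilon^{-11}\})$. The whole procedure succeeds with probability at least $0.8$. The median of $O(\log n)$ independent runs succeeds with probability $1-1/n$. ∎
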